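\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{dimineq}{The Dimension Inequality}
\newtheorem*{positivity}{Positivity}
\newtheorem*{gradeconj}{The Grade Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newenvironment{restate}[1]{\par\medskip\noindent\textbf{Theorem \ref{#1}.}\itshape}{\par\medskip}

\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ord}{ord}
\newcommand{\p}{\mathfrak{p}}
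\newcommand{\q}{\mathfrak{q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ux}{\underline{x}}
\newcommand{\uz}{\underline{z}}
\newcommand{\on}{\text{ on }}

\title[The Grade Conjecture and intersection multiplicity]{Sharp Bounds for the Grade Conjecture and Asymptotic Intersection Multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a module of dimension $r$ and finite projective dimension over a local ring $A$ of dimension $d$. In characteristic $p$, Beder found a system of parameters $\ux$ for $M$ such that $\chi_\infty(M,A/\ux)>0$ if and only if $\dim\Ext^{d-r}(M,A)=r$. We extend this to every $\ux$ that is regular at the top-dimensional primes of $A/\ux$, and show that both implications fail without such a condition. We determine the numerical invariants that force positivity, those that force $\dim\Ext^{d-r}(M,A)=r$, and all possible failures of the Grade Conjecture. The same method gives two modules of finite projective dimension with intersection multiplicity $-1$ over a hypersurface, and the optimal replacement for the Dimension Inequality over complete intersections.
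\end{abstract}

\maketitle

\section{Introduction}

Let $M$ and $N$ be nonzero modules over a local ring $A$, with $\pd M<\infty$ and $l(M\otimes N)<\infty$, and put
\[ \chi(M,N)=\sum_i(-1)^i\,l(\Tor_i(M,N)). \]
The following statements hold when $A$ is a regular local ring containing a field \cite{serre}. Their validity in general was a long-standing problem, going back to Peskine and Szpiro \cite{ps}.

\begin{dimineq} $\dim M+\dim N\le\dim A$. \end{dimineq}
\begin{positivity} If $\dim M+\dim N=\dim A$, then $\chi(M,N)>0$. \end{positivity}
\begin{gradeconj} $\grade M+\dim M=\dim A$. \end{gradeconj}

Dutta, Hochster and McLaughlin \cite{dhm} disproved Positivity, with $\pd N=\infty$. In 2026, Ma \cite{ma} disproved the other two statements by gluing their example to a regular ring. KC \cite{kc} then gave a Gorenstein counterexample to the Dimension Inequality. With both modules of finite projective dimension, he also gave counterexamples to the Dimension Inequality, to Positivity (with $\chi=0$), and to the vanishing of $\chi$ when $\dim M+\dim N<\dim A$. The rings of Ma and KC are fiber products with reducible spectrum.

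Our starting point is Beder's study \cite{beder} of Dutta's asymptotic multiplicity $\chi_\infty$. Write
\[ d=\dim A,\quad t=\depth A,\quad r=\dim M,\quad g=\grade M,\quad h=\pd M, \]
and call a system of parameters for $M$ \emph{admissible} if it is part of one for $A$. Beder's main theorem says that, in characteristic $p$, there is an admissible $\ux$ for which
\begin{equation}\label{equiv}
\chi_\infty(M,A/\ux)>0\iff\dim\Ext^{d-r}(M,A)=r.
\end{equation}
He showed that both sides hold if $g=d-r$ or $h=d-r$. He left open whether $\chi(M,A/\ux)$ is always positive, and whether $\chi_\infty(M,A/\ux)$ is positive when $\ux$ is an $A$-sequence. Ma's counterexample to the Grade Conjecture has $h=d-r$, so it satisfies both sides of \eqref{equiv}.

Theorem \ref{formula} refines \eqref{equiv} to a formula valid for every admissible $\ux$. It yields \eqref{equiv} whenever $\ux$ is regular at the top-dimensional primes of $A/\ux$. For arbitrary admissible $\ux$, the exact range of positivity is as follows.

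\begin{restate}{range}
In characteristic $p$, if $d-r\le1$, $h=d-r$, or $t=d$, then $\chi_\infty(M,A/\ux)>0$ for every admissible $\ux$. For all other possible values of $d,t,r,h$, there is an example over a complete domain with $\dim\Ext^{d-r}(M,A)=r$ and $\chi_\infty(M,A/\ux)=\chi(M,A/\ux)<0$.
\end{restate}

Next we decide when the right side of \eqref{equiv} is forced, and how far the Grade Conjecture can fail.

\begin{restate}{classification}
Nonnegative integers $d,t,r,g,h$ are the invariants of some pair $(A,M)$ if and only if
\[ g\le h\le t\le g+r\le d\le h+r,\qquad\text{and}\qquad g+r=d\ \text{ if } g\le1. \]
They force $\dim\Ext^{d-r}(M,A)=r$ if and only if $g=d-r$ or $h=d-r$.
\end{restate}

Thus $\dim A\le\grade M+2\dim M$ is sharp for every grade $\ge2$ and every $\dim M$, and both of Beder's questions have negative answers.

Our method also works over irreducible rings. Over domains of dimension $d\ge3$, the largest value of $\dim M+\dim N$ is $2d-3$ (Corollary \ref{domains}). Over complete intersections, Roberts \cite{roberts_van} and Gillet--Soul\'e \cite{gs} proved vanishing when both modules have finite projective dimension. Neither Positivity nor the Dimension Inequality holds in that setting.

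\begin{restate}{negative}
There is a four-dimensional normal hypersurface with two-dimensional modules $M$, $N$, both of finite projective dimension, such that $\chi(M,N)=-1$.
\end{restate}

\begin{restate}{ci}
Over equicharacteristic complete intersections of codimension $c\ge1$, the bound
\[ \dim M+\dim N\le\dim A+c-1 \]
is optimal for every $c$, even if $A$ is factorial and both modules have finite projective dimension.
\end{restate}

The bound itself comes from Hochster's theorem on hypersurfaces \cite{hochster}; what is new is its sharpness. The rings in these last two theorems have non-isolated singularities, and we do not settle the corresponding questions for isolated complete intersection singularities.

All the examples come from Theorem \ref{extension}, which extends a sheaf on an open subset of $\Spec A$ to a module of finite projective dimension.

\subsection{Notation}

Rings are Noetherian, modules are finitely generated, and $k$ is an arbitrary field. We write $\m$ for the maximal ideal of $A$ and $X=\Spec A$. For an open $U\subseteq X$ and a closed $T\subseteq X$, the Grothendieck group of perfect complexes on $U$ is $K_0(U)$, and that of perfect complexes on $U$ supported in $T$ is $K_0(U\on T)$. Complexes are indexed homologically, $H^i=H_{-i}$, and $G^*=\RHom(G,A)$.

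In characteristic $p$, the $n$th Frobenius functor is $F^n$. It preserves supports and finite free resolutions \cite{ps}. Following \cite{dutta}, for $\dim N\le d-r$ we put
\[ \chi_\infty(M,N)=\lim_{n\to\infty}\chi(F^n(M),N)/p^{n(d-r)}. \]
We use the Intersection Theorem \cite{ps,roberts_int}, $\dim N\le\pd M$, in all characteristics.

\section{Extending Sheaves to Modules}

We need the following consequences of \cite[5.1 and 5.2.2]{tt}.

\begin{thm}[Thomason--Trobaugh]\label{TT}
A perfect complex on $U$ with class zero in $K_0(U)$ is the restriction of a perfect complex on $X$. For every closed $T$, the following sequence is exact:
\[ K_0(X\on T\setminus U)\to K_0(X\on T)\to K_0(U\on T). \]
\end{thm}

Roberts and Srinivas \cite{rs} used this sequence to produce modules of finite length, killing unwanted homology with Koszul complexes; see also \cite{fh}. We adapt their procedure so that it preserves a prescribed sheaf of positive-dimensional support.

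\begin{thm}\label{extension}
Let $z_1,\dots,z_h\in\m$ be an $A$-sequence, let $U=X\setminus V(\uz)$, and let $g<h$. Let $E$ be a module with $\Supp E\subseteq V(z_1,\dots,z_g)$ and $\pd E_\p\le g$ for all $\p\in U$. If $[E|_U]=0$ in $K_0(U)$, then there is a module $M$ with $\pd M\le h$ and $M|_U\cong E|_U$.
\end{thm}

\begin{proof}
Put $I_n=(z_1^n,\dots,z_h^n)$, so that $I_n$ is a perfect complex and $(A/I_n)^*\cong A/I_n[-h]$. For a bounded complex $C$ with finitely generated homology, the triangle
\[ R\Gamma_{\uz}(C)\to C\to R\Gamma(U,C) \]
is the colimit of the triangles obtained by applying $\RHom(-,C)$ to $I_n\to A\to A/I_n$. Hence:

\smallskip\noindent
$(*)$ If $H_i(R\Gamma(U,C))=0$, there is a map $W[i]\to C$ that is surjective on $H_i$, where $W$ is a finite direct sum of modules $A/I_n$.

\smallskip
\emph{Step 1.} By Theorem \ref{TT}, there is a perfect complex $G$ with $G|_U\cong E|_U$. This isomorphism is an element of
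\[ H^0(U,G^*\otimes^LE)=\varinjlim\Hom_{D(A)}(I_n\otimes^LG,E). \]
After replacing $G$ by some $I_n\otimes^LG$, we have a triangle $C\to G\to E$ with $C|_U=0$.

\emph{Step 2.} Suppose that the lowest homology of $C$ is in degree $i<0$. Choose $W[i]\to C$ as in $(*)$, and replace $C$ and $G$ by the cones of $W[i]\to C$ and $W[i]\to G$. The octahedral axiom gives a new triangle $C\to G\to E$, in which $H_j(C)=0$ for $j\le i$. After finitely many steps, $H_j(G)=0$ for $j<0$. So $G$ is represented by a minimal free complex in degrees $0,\dots,s$ for some $s$.

\emph{Step 3.} Suppose that $s>h$. The hypotheses on $E$ give $G^*|_U\cong\mathcal E[-g]$, where $\mathcal E=\Ext^g(E,A)|_U$. The \v Cech complex of $\mathcal E$ involves only $z_{g+1},\dots,z_h$, so
\[ H^s(U,G^*)=H^{s-g}(U,\mathcal E)=0. \]
By $(*)$ there is a map $W[-s]\to G^*$ whose cone has no cohomology in degrees $\ge s$. The dual $G'$ of this cone is therefore represented by a free complex in degrees $<s$, and it lies in a triangle
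\[ G'\to G\to W[s-h]. \]
Since $s-h\ge1$, we still have $H_j(G')=0$ for $j<0$, and $G'|_U\cong E|_U$. Repeating, we may assume that $s\le h$.

\emph{Step 4.} The modules $H_i(G)$ with $i>0$ are supported in $V(\uz)$. If they were not all zero, take $\p$ minimal in the union of their supports. Then $\depth A_\p\ge h$, and the acyclicity lemma \cite{ps} applied to $G_\p$ gives a contradiction. So $G$ resolves $M=H_0(G)$.
\end{proof}

\begin{remark}\label{finite_length}
Steps 2--4, with $E=0$, turn any perfect complex supported in $V(\uz)$ into a module of finite projective dimension. They change its class in $K_0(X\on V(\uz))$ only by a combination of the classes $[A/I_n]$. This is the case used in \cite{rs}.
\end{remark}

Nothing unexpected happens in grade at most one \cite{ab,macrae,foxby}:

\begin{lemma}[Auslander--Buchsbaum, MacRae, Foxby]\label{low_grade}
Let $M\ne0$ and $\pd M<\infty$. If $g=0$, then $\Supp M=X$. If $g=1$, then $\Supp M\supseteq V(z)$ for a nonzerodivisor $z\in\m$. In both cases $g+r=d$, and $\chi(M,N)>0$ for every nonzero $N$ of dimension $g$ with $l(M\otimes N)<\infty$.
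\end{lemma}

For $n\ge2$, let
\[ B_n=k[[a_1,\dots,a_n,b_1,\dots,b_n]]/(a_ib_j-a_jb_i). \]
This is a normal Cohen--Macaulay domain of dimension $n+1$ with an isolated singularity. Its quotients
\[ P=k[[a_1,\dots,a_n]]\qquad\text{and}\qquad Q=k[[b_1,\dots,b_n]] \]
have supports meeting only in $\m$.

\begin{cor}\label{domains}
Let $A$ be a local domain of dimension $d\ge3$, and let $M$, $N$ be nonzero modules with $\pd M<\infty$ and $l(M\otimes N)<\infty$. Then $\dim M+\dim N\le2d-3$. Equality occurs over $B_{d-1}$.
\end{cor}

\begin{proof}
If $\dim M\ge d-1$, then $g\le1$, and the sum is at most $d$ by Lemma \ref{low_grade}. If $\dim N=d$, then $\dim M=0$. Otherwise the sum is at most $(d-2)+(d-1)$.

The punctured spectrum $U$ of $B_{d-1}$ is regular, so $E=P/a_1P$ has class $[P]-[P]=0$ in $K_0(U)$. Apply Theorem \ref{extension} with $g=2$ and a system of parameters $\uz$ such that $z_1,z_2\in\ann E$. The resulting $M$ has the same support as $E$. Take $N=Q$.
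\end{proof}

In $B_n$, put $\zeta_1=b_1$ and $\zeta_i=b_i-a_{i-1}$ for $2\le i\le n$. Then $V(\underline\zeta)$ is the $a_n$-axis, so $\underline\zeta$ is a $B_n$-sequence. It is also a regular system of parameters for $Q$. The next lemma is a case of \cite{dhm,rs}, for which we include a short proof.

\begin{lemma}\label{dhm}
For every integer $e$, there is a $B_n$-module $L$ of finite length and finite projective dimension with $\chi(L,Q)=e$.
\end{lemma}

\begin{proof}
Let $T=\Supp P$ and let $U$ be the punctured spectrum. On $U$, the module $B_n/\underline\zeta$ is an iterated extension of copies of $P/(a_1,\dots,a_{n-1})$. The latter is the cone of $a_{n-1}$ on $P/(a_1,\dots,a_{n-2})$, so it has class zero in $K_0(U\on T)$.

By Theorem \ref{TT}, the class $[B_n/\underline\zeta]\in K_0(X\on T)$ is the image of some $\alpha\in K_0(X\on\m)$. Since $\chi(-,Q)$ is defined on $K_0(X\on T)$, we get $\chi(\alpha,Q)=1$. Apply Remark \ref{finite_length} to a complex with class $e\alpha$. Koszul complexes on $n+1$ parameters have Euler characteristic zero on $Q$, so the value of $\chi(-,Q)$ is unchanged.
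\end{proof}

\section{Ext and Asymptotic Limits}

In this section $M\ne0$ has finite projective dimension, and $c=d-r$. We first recall \cite[Proposition 2.2]{beder}, which holds over any local ring.

\begin{lemma}[Beder]\label{ext_prime}
We have $\dim\Ext^c(M,A)=r$ if and only if some $\p\in\Supp M$ has $\dim A/\p=r$ and $\height\p=c$. This holds if $g=c$.
\end{lemma}

\begin{proof}
Let $\p\in\Supp M$ with $\dim A/\p=r$. Then $M_\p$ has finite length and finite projective dimension, so $A_\p$ is Cohen--Macaulay by the Intersection Theorem. Thus $\Ext^i(M,A)_\p\ne0$ exactly for $i=\height\p$. Finally, $g\le\height\p\le c$.
\end{proof}

For the rest of the section, $A$ is complete of characteristic $p$. We use these facts from \cite{dutta,seibert}.

\begin{lemma}[Dutta, Seibert]\label{limits}
If $l(M\otimes N)<\infty$ and $\dim N\le c$, then $\chi_\infty(M,N)$ exists, and it is zero if $\dim N<c$. If $L\ne0$ has finite length over a local ring of characteristic $p$ and dimension $s$, then $l(F^n(L))/p^{ns}$ has a finite limit, which is at least $1$.
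\end{lemma}

For admissible $\ux$, call $\q\supseteq\ux$ a \emph{top prime} of $\ux$ if $\dim A/\q=c$. For such $\q$, put
\[ \delta_\q=\sum_{i\ge1}(-1)^{i-1}l(H_i(\ux;A_\q)). \]
This number is nonnegative \cite{serre}, and it vanishes if $\ux$ is an $A_\q$-sequence.

\begin{thm}\label{formula}
For every admissible $\ux$,
\[ \chi_\infty(M,A/\ux)=\sum_\p\lambda_\p\,e(\ux;A/\p)+\sum_\q\delta_\q\,\chi_\infty(M,A/\q). \]
Here $\p$ runs over the primes in Lemma \ref{ext_prime}, $\q$ runs over the top primes of $\ux$, and $\lambda_\p=\lim l(F^n(M)_\p)/p^{nc}\ge1$. In particular, if $\ux$ is regular at each of its top primes, then $\chi_\infty(M,A/\ux)\ge0$ and \eqref{equiv} holds.
\end{thm}

\begin{proof}
As in \cite[Proposition 2.5]{beder}, tensor the Koszul complex on $\ux$ with a resolution of $F^n(M)$ and take Euler characteristics:
\[ e(\ux;F^n(M))=\sum_{i\ge0}(-1)^i\chi(F^n(M),H_i(\ux;A)). \]
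Divide by $p^{nc}$ and let $n\to\infty$. The left side is $\sum e(\ux;A/\p)\,l(F^n(M)_\p)$, summed over the $r$-dimensional primes of $\Supp M$. By Lemma \ref{limits}, those of height less than $c$ contribute zero in the limit. On the right, take prime filtrations of the $H_i(\ux;A)$ with $i\ge1$. By Lemma \ref{limits} again, only the top primes contribute. This gives the formula, and the last assertion follows from Lemma \ref{ext_prime}.
\end{proof}

The last assertion covers the parameters chosen in \cite{beder}, whose higher Koszul homology has finite length, and all systems of parameters for $M$ that are $A$-sequences. We now show that the second sum can outweigh the first. Recall that always $c\le h\le t\le d$.

\begin{thm}\label{range}
\begin{enumerate}
\item If $c\le1$, $h=c$, or $t=d$, then $\chi_\infty(M,A/\ux)>0$ for every admissible $\ux$.
\item Given integers $2\le c<h\le t<d$, there are a complete local domain $A$ of characteristic $p$, a module $M$ with these invariants, and an admissible $\ux$, such that $\dim\Ext^c(M,A)=r$ and
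\[ \chi_\infty(M,A/\ux)=\chi(M,A/\ux)<0. \]
\end{enumerate}
\end{thm}

\begin{proof}
(1) The case $h=c$ is \cite[Theorem 2.8]{beder}. In the other two cases $g=c$, so the first sum in Theorem \ref{formula} is positive. If $t=d$, then every $\delta_\q$ is zero. If $c\le1$, then Lemma \ref{low_grade}, applied to each $F^n(M)$, gives $\chi_\infty(M,A/\q)\ge0$.

(2) Let $k$ have characteristic $p$. Put $r=d-c$ and $j=d-t$, so that $1\le j\le r-1$. Define
\[ B=B_c,\qquad R=B[[w_1,\dots,w_{r-1}]],\qquad J=(a_1,\dots,a_c,w_1,\dots,w_j)R. \]
Then $R$ is Cohen--Macaulay of dimension $d$, and $R/J=Q[[w_{j+1},\dots,w_{r-1}]]$ has depth $t-1$. Hence $\depth J=t$, and
\[ A=R\oplus J\sqrt{w_1}\subseteq R[\sqrt{w_1}] \]
is a complete local domain of dimension $d$ and depth $t$.

The sequence $\zeta_1,\dots,\zeta_c$ is regular on $R$ and on $R/J$, hence on $A$. Extend it to an $A$-sequence $\zeta_1,\dots,\zeta_h$. Take $L\ne0$ as in Lemma \ref{dhm}, and set
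\[ M_1=A/(\zeta_1,\dots,\zeta_c),\qquad M_2=L\otimes_BA,\qquad M_3=A/(\zeta_1,\dots,\zeta_h). \]
The kernel of $B\to Q$ is maximal Cohen--Macaulay, so $\Tor_i^B(L,Q)=0$ for $i\ge2$. Since $R$ is flat over $B$ and $R/J$ is flat over $Q$, it follows that $\Tor^B_i(L,J)=0$ for $i\ge1$. Thus $\pd_AM_2=c+1\le h$, and $\dim M_2=r-1$.

The module $M=M_1\oplus M_2\oplus M_3$ has projective dimension $h$ and the same support as $M_1$. So it has dimension $r$ and grade $c$, and $\dim\Ext^c(M,A)=r$.

The sequence $\ux=(a_c,w_1,\dots,w_{r-1})$ is admissible. It is $R$-regular, so there is an exact sequence
\[ 0\to H_1(\ux;R/J)\to J/\ux J\to R/\ux\to Q\to0. \]
Exactly $j+1$ members of $\ux$ kill $R/J$, and the others form a regular sequence on it with quotient $Q$. Hence $H_1(\ux;R/J)\cong Q^{j+1}$. In the Grothendieck group of $B/a_cB$-modules, we obtain
\[ [A/\ux]=2[B/a_cB]+j[Q]. \]

The resolutions of $M_1$ and $M_2$ are extended from $B$, so we can compute with this identity. Frobenius is flat on $Q$, and $\chi(F^n(L),B/a_cB)=0$ because $F^n(L)$ has finite length. Writing $\mu=l(B/(\zeta_1,\dots,\zeta_c,a_c))$, we get
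\begin{equation}\label{values}
\chi(F^n(M_1),A/\ux)=p^{nc}(2\mu+j),\qquad \chi(F^n(M_2),A/\ux)=p^{nc}j\,\chi(L,Q).
\end{equation}
Finally $\chi(F^n(M_3),A/\ux)=0$, since it is a Koszul Euler characteristic on $h>\dim A/\ux$ elements. Therefore
\[ \chi_\infty(M,A/\ux)=\chi(M,A/\ux)=2\mu+j+j\,\chi(L,Q), \]
and we may choose $L$ to make this negative.
\end{proof}

\section{The Grade Conjecture}

In this section the characteristic is arbitrary unless stated otherwise. The use of a fiber product to obtain components of different dimensions follows Ma \cite{ma}. Our module, however, is not obtained by patching.

\begin{thm}\label{classification}
Let $M\ne0$ have finite projective dimension. Then
\begin{equation}\label{constraints}
g\le h\le t\le g+r\le d\le h+r,\qquad\text{and}\qquad g+r=d\ \text{ if } g\le1.
\end{equation}
If $g=d-r$ or $h=d-r$, then $\dim\Ext^{d-r}(M,A)=r$.

Conversely, all nonnegative integers satisfying \eqref{constraints} are realized over a complete local $k$-algebra. If $g<d-r<h$, they are realized with $\dim\Ext^{d-r}(M,A)<r$.
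\end{thm}

\begin{proof}
The inequalities $g\le h\le t$ are standard, and $t\le g+r\le d$ is \cite[Lemma 3.1]{beder}, due to Peskine and Szpiro. The rest of \eqref{constraints} follows from the Intersection Theorem and Lemma \ref{low_grade}.

The case $g=d-r$ is in Lemma \ref{ext_prime}. Suppose that $h=d-r$, a case treated in \cite{beder} for rings containing a field. We may assume $A$ complete. Choose a prime $\mathfrak a$ with $\dim A/\mathfrak a=d$, and a system of parameters $\underline y$ for $M/\mathfrak aM$. The Intersection Theorem for $N=A/(\mathfrak a,\underline y)$ gives $\dim M/\mathfrak aM\ge d-h=r$. So some $\p\in\Supp M$ contains $\mathfrak a$ and has $\dim A/\p=r$. As $A$ is catenary, $\height\p=d-r$, and Lemma \ref{ext_prime} applies.

For the converse, first let $g+r=d$. Take
\[ A=k[[u_1,\dots,u_d]]\ltimes k[[u_1,\dots,u_t]],\qquad M=A/(u_1,\dots,u_g)\oplus A/(u_1,\dots,u_h). \]

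Now let $g+r<d$. Then \eqref{constraints} gives $2\le g<h$ and $r\ge1$. Put $B=B_{g+r-1}$, which has dimension $g+r\ge t$. Let $D=k[[b_1,\dots,b_{t-1}]]$, viewed as a quotient of $Q$, and define
\[ C=D[[u_1,\dots,u_{d-t+1}]],\qquad A=B\times_DC. \]
Then $\dim A=d$, and the sequence $0\to A\to B\oplus C\to D\to0$ gives $\depth A=t$.

The support of $P$ meets $\Spec C$ only in $\m$. At every other prime $\p$ of this support, $A_\p=B_\p$ is regular. The module
\[ E=P/(a_1,\dots,a_{g-1}) \]
therefore has dimension $r$ and grade $g$, and $\pd E_\p\le g$ for $\p\ne\m$.

Choose an $A$-sequence $z_1,\dots,z_h$ with $z_1,\dots,z_g\in\ann E$, and let $U=X\setminus V(\uz)$. Since $E$ is the cone of $a_{g-1}$ on $P/(a_1,\dots,a_{g-2})$, which is perfect on $U$, we have $[E|_U]=0$. Let $M'$ be given by Theorem \ref{extension}, and put $M=M'\oplus A/\uz$. Then
\[ \pd M=h,\qquad\Supp M=\Supp E\cup V(\uz),\qquad\dim V(\uz)=d-h\le r. \]
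So $M$ has dimension $r$ and grade $g$. If $h>d-r$, the only $r$-dimensional prime of $\Supp M$ is $\ann E$. It has height $g<d-r$, so $\dim\Ext^{d-r}(M,A)<r$ by Lemma \ref{ext_prime}.
\end{proof}

This answers Beder's question about $A$-sequences, and shows that the remaining implication of \eqref{equiv} also fails for arbitrary admissible $\ux$.

\begin{cor}
In every characteristic $p>0$:
\begin{enumerate}
\item There is a module $M$ of finite projective dimension with a system of parameters $\ux$ that is an $A$-sequence and has $\chi_\infty(M,A/\ux)=0$.
\item There are $A$, $M$ and an admissible $\ux$ such that $\dim\Ext^{d-r}(M,A)<r$ and $\chi_\infty(M,A/\ux)>0$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Take $(d,t,r,g,h)=(5,4,2,2,4)$ in Theorem \ref{classification}. Since $r\le t$, prime avoidance gives a system of parameters for $M$ that is an $A$-sequence. Apply Theorem \ref{formula}.

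(2) Call the example just obtained $(A',M',\ux')$. Choose an $A'$-sequence $\uz$ of length $3$ that is a system of parameters for $A'/\ux'$. Let $A''$, $\ux''$, $M_1$, $M_2$ be the ring, parameters and modules in the proof of Theorem \ref{range}(2), with $\chi(L,Q)=1$. Using completed tensor products over $k$, put
\[ A=A'\hat\otimes A'',\qquad M=(M'\hat\otimes M_1)\oplus(A'/\uz\mathbin{\hat\otimes}M_2),\qquad\ux=(\ux',\ux''). \]
The second summand has dimension less than $r=\dim M$. For the first, the K\"unneth formula identifies $\Ext^{d-r}$ with $\Ext^3(M',A')\hat\otimes M_1$, which also has dimension less than $r$. Euler characteristics are multiplicative, so (1) and \eqref{values} give
\[ \chi_\infty(M,A/\ux)=0+j\,e(\uz;A'/\ux')>0.\qedhere \]
\end{proof}

\section{The Complete Intersection Case}

We begin with Positivity. By Lemma \ref{low_grade}, the dimension in the next theorem is the smallest possible for a Cohen--Macaulay ring.

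\begin{thm}\label{negative}
The ring
\[ A=k[[x,y,w,v,v']]\big/\big(w(w-xy)+v'x^4(x^2-y)+vy^4(y^2-x)\big) \]
is a normal domain of dimension $4$. It has two-dimensional modules $M$ and $N$, both of finite projective dimension, with $l(M\otimes N)<\infty$ and $\chi(M,N)=-1$. In characteristic $p$, also $\chi_\infty(M,N)=-1$.
\end{thm}

\begin{proof}
The derivatives of the equation with respect to $v$ and $v'$ show that the singular locus lies in $V(x,y)$, which has codimension $2$. So $A$ is normal.

Put $a=w-xy+x^3$, and let
\[ E=A/(v,w,x^2-y)\cong k[[x,v']],\qquad H=A/(v,w,x)\cong k[[y,v']]. \]
Modulo $(v,a)$ the equation becomes $(1+v')x^4(x^2-y)$, and modulo $(v,x)$ it becomes $w^2$. Thus $(v,a)$ and $(v,x)$ are $A$-sequences, and $T=V(v,a)$ is the union of $\Supp E$ and $\Supp H$. In the Grothendieck group of modules supported in $T$, we have $[A/(v,a)]=[E]+4[H]$ and $[A/(v,x)]=2[H]$. Hence
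\begin{equation}\label{relation}
[E]=[A/(v,a)]-2[A/(v,x)].
\end{equation}

Let $\uz=(v,a,y)$. Then $V(\uz)$ is the $v'$-axis, so $\uz$ is an $A$-sequence. Its complement $U$ is regular along $T$. Therefore \eqref{relation} holds in $K_0(U)$, where its right side vanishes by the Koszul resolutions. Theorem \ref{extension} gives a module $M$ of finite projective dimension with $M|_U\cong E|_U$. Since $V(\uz)\subseteq\Supp E$, we have $\Supp M=\Supp E$. As $E$ is a regular local ring, the class of a module supported there is determined by its generic length, so $[M]=[E]$.

Let $N$, $E'$, $T'$ be the images of $M$, $E$, $T$ under the involution exchanging $x$ with $y$ and $v$ with $v'$. On $T\cap T'$ we have $v=v'=w=0$ and $x(x^2-y)=y(y^2-x)=0$, so $T\cap T'=\{\m\}$.

Because $\pd N<\infty$, the function $\chi(-,N)$ is additive on modules supported in $T$. Use \eqref{relation}, and then $[N]=[E']$:
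\begin{align*}
\chi(M,N)&=\chi(A/(v,a),N)-2\chi(A/(v,x),N)\\
&=l(E'/(v,a)E')-2\,l(E'/(v,x)E').
\end{align*}
In $E'\cong k[[y,v]]$ we have $x=y^2$ and $a=-y^3+y^6$. So $\chi(M,N)=3-4=-1$.

In characteristic $p$, flatness of Frobenius on $E'$ gives
\[ \chi(F^n(M),N)=\chi(F^n(M),E')=p^{2n}\chi(M,E')=-p^{2n}.\qedhere \]
\end{proof}

For the Dimension Inequality, we need relations in $K_0(U)$ that come from modules which are not perfect on $U$.

\begin{lemma}\label{modulus}
Let $E$ be a module and $s\in\m$, and suppose that $\pd E_\p<\infty$ whenever $s\notin\p$. Then all large integers $\nu$ have the following property. If $a,b$ are $E$-regular, $a-b\in(s^\nu)+\ann E$, and $E/aE$ is perfect on an open set $U$, then $E/bE$ is perfect on $U$ and
\[ [E/aE]=[E/bE]\quad\text{in }K_0(U). \]
\end{lemma}

\begin{proof}
Truncating a free resolution gives a triangle $G\to E\to\Omega[d]$, with $G$ perfect and $\Omega$ a $d$th syzygy of $E$. The module $\Ext^d(E,\Omega)$ is supported in $V(s)$, so it is killed by $s^\nu$ for large $\nu$. Hence multiplication by $a-b$ on $E$ factors in $D(A)$ as $\beta\alpha$, with $\alpha\colon E\to G$ and $\beta\colon G\to E$.

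Let $\psi=(a,\beta)\colon E\oplus G\to E$. Then $a$ and $b$ are the composites of $\psi$ with the maps $(1,0)$ and $(1,-\alpha)$ from $E$ to $E\oplus G$. Both of these maps have cone $G$. The octahedral axiom gives triangles
\[ G\to E/aE\to\cone\psi,\qquad G\to E/bE\to\cone\psi, \]
and the lemma follows.
\end{proof}

We apply this to a configuration of six surfaces. Let $R=k[[x_1,x_2,x_3]]$, with indices read modulo $3$, and put
\[ y_i=x_i-x_{i+1}^3-x_{i+2}^2,\qquad\pi=x_1x_2x_3,\qquad\pi'=y_1y_2y_3. \]
The $y_i$ form a regular system of parameters.

\begin{lemma}\label{curves}
For every $\nu\ge1$, there are an integer $e\ge1$ and nonunits $\gamma_i,\gamma_i'\in R$ such that
\begin{align*}
x_{i+2}^e&\equiv\gamma_i\,x_{i+1}^e\pmod{x_i,\ (y_iy_{i+2})^\nu},\\
y_{i+2}^e&\equiv\gamma'_i\,y_{i+1}^e\pmod{y_i,\ x_{i+2}^\nu}.
\end{align*}
The sets
\[ T=\bigcup_iV(x_i,\ x_{i+1}x_{i+2}y_{i+1}\gamma_i),\qquad T'=\bigcup_iV(y_i,\ y_{i+1}y_{i+2}x_ix_{i+1}\gamma_i') \]
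are one-dimensional and meet only in the closed point.
\end{lemma}

\begin{proof}
The set $V(\pi,\pi')$ is the union of the nine irreducible curves $\Gamma_{ij}=V(x_i,y_j)$. Up to cyclic symmetry, they are parametrized as follows.
\[
\begin{array}{c|c|c}
 &(x_1,x_2,x_3)&(\ord_\tau y_2,\ \ord_\tau y_3)\\\hline
\Gamma_{11}&(0,-\tau^2,\tau^3)&(2,3)\\
\Gamma_{21}&(\tau^2,0,\tau)&(3,1)\\
\Gamma_{31}&(\tau^3,\tau,0)&(1,2)
\end{array}
\]
In particular, exactly one of the $x_i$ and exactly one of the $y_j$ vanish on each curve.

The ring $O=R/(x_i,(y_iy_{i+2})^\nu)$ is Cohen--Macaulay of dimension one, with branches $\Gamma_{ii}$ and $\Gamma_{i,i+2}$. By the first two rows, the fraction $\xi=x_{i+2}^2/x_{i+1}^3$ has nonnegative order on both branches, so it is integral over $O$. Thus $x_{i+1}^lO[\xi]\subseteq O$ for some $l$. For $n>l$ we get
\[ x_{i+2}^{2n}=x_{i+1}^{2n}\cdot x_{i+1}^n\xi^n,\qquad x_{i+1}^n\xi^n\in x_{i+1}O. \]
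The third row gives the same argument for $y_{i+2}^2/y_{i+1}^3$ over $R/(y_i,x_{i+2}^\nu)$, whose only branch is $\Gamma_{i+2,i}$. Take $e=2n$ with $n$ large.

The congruences show that $\gamma_i$ does not vanish on $\Gamma_{ii}$ or $\Gamma_{i,i+2}$, and that $\gamma'_i$ does not vanish on $\Gamma_{i+2,i}$. So $T$ and $T'$ are curves. Moreover, $T$ contains no $\Gamma_{ij}$ with $j\ne i+1$, and $T'$ contains no $\Gamma_{ij}$ with $j=i+1$. Since $T\cap T'\subseteq V(\pi,\pi')$, the intersection is the closed point.
\end{proof}

\begin{thm}\label{ci}
Let $c\ge1$.
\begin{enumerate}
\item Let $A$ be the quotient of an equicharacteristic regular local ring by a regular sequence of length $c$. If $M,N\ne0$, $\pd M<\infty$ and $l(M\otimes N)<\infty$, then $\dim M+\dim N\le\dim A+c-1$.
\item There is a complete factorial $k$-algebra $A$, a complete intersection of codimension $c$, over which equality holds for two modules that both have finite projective dimension.
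\end{enumerate}
\end{thm}

\begin{proof}
(1) Write $A=S/(f_1,\dots,f_c)$. Then $M$ has finite projective dimension over the hypersurface $S/f_1$, where the Dimension Inequality holds \cite{hochster}.

(2) \emph{The ring.} Put $m=c+2$. Adjoin to $R$ power series variables $u_{\alpha l}$, $u'_{\alpha l}$, $v_\alpha$, $v'_\alpha$, for $1\le\alpha\le c$ and $1\le l\le m$. Let $A$ be the quotient by
\[ f_\alpha=\sum_lu_{\alpha l}u'_{\alpha l}+v_\alpha\pi+v'_\alpha\pi'\qquad(1\le\alpha\le c). \]
The $f_\alpha$ form a regular sequence, since modulo $v,v'$ they are nonzero forms in disjoint sets of variables. With $\rho=1+c(m+1)$, we have $d=2\rho+1-c$.

By the Jacobian criterion, a singular prime contains $\pi$ and $\pi'$, and for some $\alpha$ it contains all the $u_{\alpha l}$ and $u'_{\alpha l}$. The singular locus thus has codimension at least $2m-c>3$. So $A$ is factorial by Grothendieck's theorem \cite[XI, 3.14]{sga2}.

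Consider the quotients
\[ \Lambda=A/(\pi,u',v')=(R/\pi)[[u,v]],\qquad\Lambda'=A/(\pi',u,v)=(R/\pi')[[u',v']], \]
and the modules $E_i=\Lambda/x_i\Lambda$ and $E_i'=\Lambda'/y_i\Lambda'$. Choose one $\nu$ that satisfies Lemma \ref{modulus} for all the pairs $(E_i,\pi')$ and $(E'_i,\pi)$, and apply Lemma \ref{curves} with this $\nu$.

Let $Z\subseteq\Spec\Lambda$ and $Z'\subseteq\Spec\Lambda'$ be the inverse images of $T$ and $T'$. Both have dimension $\rho$, and $Z\cap Z'=\{\m\}$. The set $\Sigma$ of singular points of $X$ lying in $Z$ has dimension at most $\rho-m$. The module
\[ E=\bigoplus_iE_i/\gamma_iE_i \]
is Cohen--Macaulay of dimension $\rho$, and is supported in $Z$.

\emph{The class of $E$.} Let $U$ be an open set disjoint from $\Sigma$, so that every module supported in $Z$ is perfect on $U$. For $a\in R$ with $V(x_i,a)\subseteq T$, write $[a]_i=[E_i/aE_i]\in K_0(U)$. Then $[ab]_i=[a]_i+[b]_i$. By Lemma \ref{curves},
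\[ y_{i+1}^\nu x_{i+2}^e\equiv y_{i+1}^\nu\gamma_ix_{i+1}^e\pmod{x_i,\ \pi'^{\,\nu}}. \]
Lemma \ref{modulus} now gives
\[ [\gamma_i]_i=e\big([x_{i+2}]_i-[x_{i+1}]_i\big). \]
Since $[x_j]_i=[x_i]_j$ for $i\ne j$, these expressions sum to zero; this is the familiar cancellation around a triangle of lines. Hence $[E|_U]=0$.

\emph{The modules.} Let $Y$ be any closed set of dimension at most $\rho$ with $Y\cap Z=\{\m\}$. Put $g=d-\rho=\rho+1-c$ and $h=\rho+1$. Then $Z$ has codimension $g$, and $\Sigma$ has codimension at least $g+m\ge h$.

Choose $z_1,\dots,z_h$ successively, with $z_i$ vanishing on $Z$ for $i\le g$ and on $\Sigma$ for $i>g$. By prime avoidance, we can keep $z_i$ outside the minimal primes of $(z_1,\dots,z_{i-1})$, and outside the generic points of $Y\cap V(z_1,\dots,z_{i-1})$ other than $\m$. Then $\uz$ is an $A$-sequence, and
\[ \Sigma\subseteq V(\uz),\qquad V(\uz)\cap Y=\{\m\},\qquad\dim V(\uz)=\rho-c<\rho. \]
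The set $U=X\setminus V(\uz)$ is regular along $Z$, so $\pd E_\p\le g$ for $\p\in U$. Theorem \ref{extension} gives a module of finite projective dimension and of dimension $\rho$, supported in $Z\cup V(\uz)$. Its support meets $Y$ only in $\m$.

Let $M$ be the module obtained with $Y=Z'$. The last two steps apply equally to $\bigoplus_iE_i'/\gamma_i'E'_i$ and $Z'$, using the second congruence of Lemma \ref{curves} multiplied by $(x_ix_{i+1})^\nu$. Taking $Y=\Supp M$ there, we obtain $N$ with $\pd N<\infty$, $\dim N=\rho$ and $l(M\otimes N)<\infty$. Finally,
\[ \dim M+\dim N=2\rho=d+c-1.\qedhere \]
\end{proof}

\end{document}
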